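\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title[Surfaces with birational Albanese map]
{The sharp Severi inequality for surfaces with birational Albanese map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a minimal complex projective surface whose Albanese map is
birational onto its image satisfies $K^{2} \ge 6\chi$.
This improves the bound $K^{2} \ge 5\chi$ of Barja, Pardini and Stoppino
to the optimal one. We also obtain the optimal slope inequality for fibred
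surfaces whose general fibre is mapped birationally by the Albanese map.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec-introduction}

The geography of surfaces asks how the geometry of a minimal complex
projective surface $S$ constrains the numbers $K_{S}^{2}$ and
$\chi(\cO_{S})$. For irregular surfaces, the main source of constraints is
the Albanese map. When its image is a surface, we have the
\emph{Severi inequality}
\[
	K_{S}^{2} \ge 4\chi(\cO_{S}).
\]
Equality is attained by double covers of abelian surfaces. One therefore
expects a better constant when the Albanese map is birational onto its image.

We determine this constant. Everything below is defined over $\CC$.

\begin{theorem}\label{thm-main}
Let $S$ be a minimal smooth projective surface. Suppose that there is a
morphism $a : S \to A$ to an abelian variety which is birational onto its
image. Then
\[
	K_{S}^{2} \ge 6\chi(\cO_{S}),
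\]
or equivalently $K_{S}^{2} \ge c_{2}(S)$.
\end{theorem}

A smooth ample divisor $S$ in an abelian threefold has $K_{S}^{2} = S^{3}$ and
$\chi(\cO_{S}) = S^{3}/6$, so the constant is optimal.

There is a relative version. For a fibration $\pi : S \to B$ of genus $g$ over
a curve of genus $b$, put $K_{\pi} = K_{S} - \pi^{*}K_{B}$ and
$\chi_{\pi} = \chi(\cO_{S}) - (g-1)(b-1)$.

\begin{theorem}\label{thm-slope}
Let $\pi : S \to B$ be a relatively minimal fibration of genus $g \ge 2$.
Suppose that there is a morphism $a : S \to A$ to an abelian variety which maps
a general fibre birationally onto its image. Then
$K_{\pi}^{2} \ge 6\chi_{\pi}$.
\end{theorem}

Equality holds for Lefschetz pencils on abelian surfaces, for which
$\chi_{\pi} = g-1$ and $K_{\pi}^{2} = 6(g-1)$.

We recall the earlier work. The Severi inequality was proved by Manetti when
$K_{S}$ is ample (\cite{Man03}) and by Pardini in general (\cite{Par05}).
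The case of equality was described in \cite{BPS16, LZ19}.
Barja, Pardini and Stoppino then refined the inequality according to the degree
of the Albanese map. In the situation of Theorem \ref{thm-main} they proved
$K_{S}^{2} \ge 5\chi(\cO_{S})$ (\cite{BPS20}). This placed the optimal constant
between $5$ and $6$, and to our knowledge its value has remained open.
For fibrations, Xiao proved that $K_{\pi}^{2} \ge 4\chi_{\pi}$ whenever
$q(S) > b$ (\cite{Xia87}).

If $a$ is an immersion, then $\Omega_{S}$ is globally generated, and
Theorem \ref{thm-main} is just the non-negativity of its Segre number.
In general $a$ may contract curves, and its image may have cuspidal edges which
pass through the images of these curves. We deal with both phenomena in the
following statement, which holds for surfaces of any Kodaira dimension.

\begin{theorem}\label{thm-pinch}
Let $S$ be a smooth projective surface and let $f : S \to \PP^{N}$ be a
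morphism which is birational onto its image and contracts no $(-1)$-curve.
Put $L = f^{*}\cO(1)$. Then
\[
	K_{S}^{2} - c_{2}(S) + 4K_{S}\cdot L + 6L^{2} \ge 0.
\]
\end{theorem}

For an embedding $f$, the left side is the classical number of pinch points of
a general projection to $\PP^{3}$. Theorem \ref{thm-main} follows from
Theorem \ref{thm-pinch} by Pardini's covering trick (\cite{Par05}).
To prove Theorem \ref{thm-pinch}, we project $S$ to a plane and estimate from
both sides the self-intersection of the ramification curve in the fibre product
of $S$ with itself. For generic covers of the plane, self-intersections of this
kind were used by Kulikov (\cite{Kul99}).

Section \ref{sec-glossary} fixes the notation and collects the intersection
numbers we need. Section \ref{sec-positivity} contains the main step,
Proposition \ref{prop-positivity}. The three theorems are deduced in
Section \ref{sec-proof}.

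\section{A glossary of cycles on the fibre product}
\label{sec-glossary}

\begin{definition}\label{dfn-cover}
A \emph{cover} is a generically finite morphism $h : S \to X$ of smooth
connected projective surfaces which contracts no $(-1)$-curve.
Let $n$ be its degree and let $S \to \Sigma \to X$ be its Stein factorization.
Thus $\Sigma$ is normal and $S$ is its minimal resolution.
\begin{enumerate}
	\item Put
	\[
		\nu(h) := K_{S}^{2} - c_{2}(S) - K_{S}\cdot h^{*}K_{X} + n\,c_{2}(X).
	\]
	\item Let $Y$ be the blow-up of $S \times S$ along the diagonal, with
	exceptional divisor $P$ and projections $p_{1}, p_{2} : Y \to S$.
	The points of $P$ are the tangent directions of $S$.
	\item The inverse image in $Y$ of the diagonal
	$\Delta_{X} \subset X \times X$ has ideal $I_{P}I_{W}$ for a unique
	subscheme $W$, the \emph{double point scheme}.
	The set $W \cap P$ consists of the tangent directions killed by $dh$.
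	\item A point $(x, x) \in \Sigma \times \Sigma$ is \emph{special} if $x$
	is a singular point of $\Sigma$. Let $Y^{\circ} \subset Y$ be the
	complement of the fibres over the special points.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem-components}
The scheme $W$ is a local complete intersection of pure dimension two, and
$\dim (W \cap P \cap Y^{\circ}) \le 1$. Its cycle is
\[
	[W] = T + W^{c},
\]
where $T$ is a reduced sum of components dominating $X$, and every component of
$W^{c}$ maps to a point of $\Sigma \times \Sigma$.
A component of $W^{c}$ which meets $P$ maps to a special point.
\end{lemma}

\begin{proof}
The scheme $W$ is locally defined by two equations in the fourfold $Y$.
Both $S \times_{X} S$ and $W \cap P$ have dimension at most two, which gives the
first assertion. Over the smooth locus of $\Sigma$ no curve is contracted, so
$dh$ is zero at only finitely many points there. This gives the second.

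Away from the images of the singular points of $\Sigma$, the morphism
$S \times_{X} S \to X$ is finite, flat and generically \'etale. So a component
of $W$ either dominates $X$ and has multiplicity one, or maps to a point of $X$.
In the second case it maps to a point of $\Sigma \times \Sigma$. The fibre of
$Y$ over a non-special point of the diagonal is a curve, and the last assertion
follows.
\end{proof}

\begin{lemma}\label{lem-numbers}
We have $P^{2}\cdot [W] = -\nu(h)$. If $L$ is a divisor on $S$ of degree zero
on every curve contracted by $h$, then for $i = 1, 2$,
\[
	P \cdot p_{i}^{*}L \cdot T = (K_{S} - h^{*}K_{X})\cdot L.
\]
\end{lemma}

\begin{proof}
Let $N = p_{1}^{*}h^{*}T_{X}$ and $\xi = -P|_{P}$. By
Lemma \ref{lem-components}, the residual intersection theorem
(\cite[Theorem 9.2]{Ful98}) says that the pull-back of $[\Delta_{X}]$ to $Y$ is
$c_{1}(N)\cdot P - P^{2} + [W]$. The restriction of this pull-back to $P$ is
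$c_{2}(N)$, since $P$ maps into $\Delta_{X}$. Hence
\[
	P \cdot [W] = (c_{2}(N) + c_{1}(N)\xi + \xi^{2}) \cap [P].
\]
The push-forwards of $\xi$, $\xi^{2}$, $\xi^{3}$ to $S$ are $1$, $K_{S}$,
$K_{S}^{2} - c_{2}(S)$. Multiplying by $\xi$ gives the first formula.
Multiplying by $L$ gives the second, because $p_{i}^{*}L$ is numerically trivial
on every component of $W^{c}$.
\end{proof}

Let $T' \to T$ be a resolution. It is a disjoint union of smooth projective
surfaces, of total degree $n(n-1)$ over $X$. We keep the letter $P$ for the
pull-back of $P$ to $T'$, which is an effective divisor. A curve on $T'$ is
\emph{special} if it maps to a special point. Special curves are contracted by
$T' \to X$, so their intersection matrix is negative definite.
We will use the standard consequence, the \emph{negativity lemma}:
a $\QQ$-divisor which is effective away from the special curves, and has degree
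zero on each of them, is effective.

\begin{definition}\label{dfn-defect}
Let $V$ be the unique $\QQ$-divisor supported on the special curves such that
\[
	D := P + V
\]
has degree zero on every special curve. The \emph{defect} of $h$ is
\[
	\Lambda(h) := \nu(h) + D^{2}.
\]
\end{definition}

The divisor $D$ is effective by the negativity lemma. If we blow up $T'$, then
$D$ is replaced by its pull-back. So $\Lambda(h)$ does not depend on $T'$.

\begin{lemma}\label{lem-local}
\begin{enumerate}
	\item If $\Sigma$ is smooth, then $\Lambda(h) = 0$.
	\item Let $\varphi : X \to X'$ be a finite morphism of smooth projective
	surfaces which is \'etale at the images of the singular points of $\Sigma$.
	Then $\Lambda(\varphi h) = \Lambda(h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $D \cdot V = 0$, we have $P^{2}\cdot T = D^{2} + V^{2}$.
By Lemma \ref{lem-numbers},
\[
	\Lambda(h) = -P^{2}\cdot W^{c} - V^{2}.
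\]
The right side depends only on the subscheme $W \subset Y$ in a neighbourhood of
the fibres over the special points. It vanishes if there are none, which
proves (1).

In (2), the two covers have the same $\Sigma$. For every singular point $x$,
the subschemes $X \times_{X'} X$ and $\Delta_{X}$ of $X \times X$ agree near the
image of $(x, x)$. Thus the two double point schemes agree in such a
neighbourhood.
\end{proof}

For covers of the plane, we can read off $D^{2}$ by counting sections.

\begin{lemma}\label{lem-volume}
Let $h : S \to \PP^{2}$ be a cover. Let $L$ and $H$ be the pull-backs of
$\cO(1)$ to $S$ and to $T'$. For positive integers $c$ and $k$, let
$v_{c,k}(h)$ be the dimension of the space of sections of $kcH$ which vanish
along $kP$ away from the special curves. If $c$ is large, then for sufficiently
divisible $k \to \infty$,
\[
	v_{c,k}(h) = \frac{k^{2}}{2}
	\left(c^{2}n(n-1) - 2c\,(K_{S} + 3L)\cdot L + D^{2}\right) + o(k^{2}).
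\]
\end{lemma}

\begin{proof}
Both $H$ and $D$ have degree zero on the special curves. By the negativity
lemma, the space in question is $H^{0}(T', k(cH - D))$ when $kD$ is integral.

We claim that $cH - D$ is nef for large $c$. Let $C$ be a curve with
$H \cdot C = 0$. It maps to a point of $\Sigma \times \Sigma$. If this point is
special or is off the diagonal, then $D \cdot C = 0$. Otherwise $C$ maps to a
point of $S \times S$, and $D \cdot C = P \cdot C \le 0$.
Now $H$ is nef and big on every component of $T'$, so $c_{0}H - D$ is
$\QQ$-linearly equivalent to an effective divisor for some $c_{0}$. It is
negative on only finitely many curves, and these have positive $H$-degree.
The claim follows.

The lemma is now the asymptotic Riemann--Roch formula for a nef divisor,
together with $H^{2} = n(n-1)$ and
$D \cdot H = P \cdot H = (K_{S} + 3L)\cdot L$ (Lemma \ref{lem-numbers}).
\end{proof}

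\section{A positivity result on covers of surfaces}
\label{sec-positivity}

This section is devoted to the following statement.

\begin{proposition}\label{prop-positivity}
Every cover $h$ satisfies $\Lambda(h) \ge 0$.
\end{proposition}

\begin{remark}
\begin{enumerate}
	\item There is no assumption on the singularities of $\Sigma$ or on the
	ramification of $h$.
	\item The proof is an induction along a resolution of $\Sigma$. The
	blow-up in Step 3 only works for a general projection, and the cover it
	produces is no longer general. For this reason we deform the cover
	\emph{at every stage} of the induction.
\end{enumerate}
\end{remark}

We need two known facts about normal surface singularities.

\begin{theorem}[Zariski, \cite{Zar39, Lip78}]\label{thm-Zariski}
Starting with a normal surface, blow up the maximal ideal of a singular point,
normalize, and repeat. This process reaches a smooth surface after finitely many
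steps.
\end{theorem}

We write $\ell(\Sigma)$ for the number of steps. It is a sum of local
contributions from the singular points of $\Sigma$.

For the second fact, compare \cite{OWY16}. We include the short proof.

\begin{lemma}\label{lem-genus}
Let $x$ be a point of a normal surface $\Sigma$, and let $(t, u)$ be an ideal of
$\cO_{\Sigma, x}$ whose integral closure is $\fm_{x}$.
Let $\rho : S_{1} \to \Sigma$ be a resolution such that
$(t, u)\cO_{S_{1}} = \cO_{S_{1}}(-Z)$ near $\rho^{-1}(x)$, for a divisor $Z$
supported on $\rho^{-1}(x)$. Then $K_{S_{1}}\cdot Z + Z^{2} \ge -2$.
\end{lemma}

\begin{proof}
We work over $\cO_{\Sigma, x}$. The ideal $\rho_{*}\cO(-Z)$ is the integral
closure of $(t, u)$. So there is an exact sequence
\[
	0 \to \CC \to H^{0}(\cO_{Z}) \to R^{1}\rho_{*}\cO(-Z) \to
	R^{1}\rho_{*}\cO \to H^{1}(\cO_{Z}) \to 0.
\]
A general linear combination of $t$ and $u$ gives an injection
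$\cO \to \cO(-Z)$ whose cokernel has support finite over $\Sigma$.
Hence $R^{1}\rho_{*}\cO(-Z)$ is a quotient of $R^{1}\rho_{*}\cO$.
Comparing lengths in the sequence, we get $\chi(\cO_{Z}) \le 1$.
We conclude by the adjunction formula.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-positivity}]
We use induction on $\ell(\Sigma)$. The case $\ell(\Sigma) = 0$ is
Lemma \ref{lem-local}(1). Otherwise, fix a singular point $x \in \Sigma$.
We use the same letter for a cover and for the finite morphism which it induces
on $\Sigma$.

\medskip

\textsf{Step 1.} We may assume that $X = \PP^{2}$ and that
$L = h^{*}\cO(1)$ is very ample on $\Sigma$.

\medskip

Take a very ample line bundle on $X$ whose pull-back to $\Sigma$ is very ample.
Three general sections define a finite morphism $\varphi : X \to \PP^{2}$ which
is \'etale at the images of the singular points. By Lemma \ref{lem-local}(2),
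we may replace $h$ by $\varphi h$.

\medskip

\textsf{Step 2.} We may assume in addition that:
\begin{enumerate}
	\item[(a)] local coordinates $t, u$ at $h(x)$ generate an ideal of
	$\cO_{\Sigma, x}$ whose integral closure is $\fm_{x}$;
	\item[(b)] $\Sigma \to \PP^{2}$ is \'etale at all other points over $h(x)$.
\end{enumerate}

\medskip

Both conditions hold for the morphism given by a general triple of sections of
$L$. Indeed, its members through $x$ form a general pencil in
$H^{0}(\Sigma, L \otimes \fm_{x})$, and this space generates
$L \otimes \fm_{x}$. Condition (a) holds because two general linear combinations
of generators of $\fm_{x}$ generate a reduction of $\fm_{x}$ (\cite{NR54}).
Condition (b) is Bertini's theorem.

Let $h$ be given by the triple $\mathbf{f}$, and let $\mathbf{g}$ be a general
triple. For $s$ in a Zariski neighbourhood $U \subset \mathbb{A}^{1}$ of $0$,
the triple $\mathbf{f} + s\mathbf{g}$ defines a finite morphism
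$h_{s} : \Sigma \to \PP^{2}$, with $h_{0} = h$. It satisfies (a) and (b) for all
but finitely many $s$. So it is enough to show that
$\Lambda(h_{0}) \ge \Lambda(h_{s})$ for very general $s$.
Neither $n$ nor $\nu(h_{s})$ depends on $s$. By Lemma \ref{lem-volume}, it
suffices to prove that
\begin{equation}\label{eqn-semicontinuity}
	v_{c,k}(h_{0}) \ge v_{c,k}(h_{s})
	\quad \mbox{for all $c$ and $k$.}
\end{equation}
This is a version of the upper semicontinuity of the volume of a Weil divisor
(compare \cite[Chapter 5]{Kol23}). We prove it directly.

The finite morphism $\Sigma \times U \to \PP^{2} \times U$ is \'etale over an
open set which is dense in every $\PP^{2} \times \{s\}$.
Let $\cT \subset Y \times U$ be the closure of the set of triples $(p, q, s)$
over this open set such that $p \ne q$ and $h_{s}(p) = h_{s}(q)$.
Its fibre over $s$ contains the surface $T_{s}$ attached to $h_{s}$, and is
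contained in the double point scheme of $h_{s}$.
Let $R$ be the normalization of the image of $\cT$ in
$\Sigma \times \Sigma \times U$. It is a normal threefold, possibly
disconnected, and it is finite over $\PP^{2} \times U$. It is \'etale over the
open set above. So the fibre $R_{0}$ is generically reduced and is birational to
$T_{0}$. Since $R$ is normal, $R_{0}$ is reduced.

Let $\cT^{\circ}$ be the normalization of $\cT \cap (Y^{\circ} \times U)$. Let
\[
	M \subset H^{0}(R, \cO(kc))
\]
be the $\CC[U]$-submodule of sections whose pull-back to $\cT^{\circ}$ vanishes
along $kP$. It is finitely generated and torsion free, hence free.
If $s$ is transcendental over a finitely generated field of definition of all
our data, the fibres over $s$ are obtained from the generic fibres by extending
the base field. For such $s$,
\[
	\operatorname{rank} M = v_{c,k}(h_{s}).
\]

By Lemma \ref{lem-components}, the divisor $P$ on $\cT^{\circ}$ meets every
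fibre over $U$ in dimension at most one. So none of its components lies in a
fibre. It follows that $M$ is saturated in $H^{0}(R, \cO(kc))$.
Let $M_{0}$ be the fibre of $M$ at $0 \in U$. By saturation and the reducedness
of $R_{0}$, both restriction maps
\[
	M_{0} \to H^{0}(R_{0}, \cO(kc)) \to H^{0}(T_{0}', kcH)
\]
are injective. Let $\sigma \in M$ and let $z$ be a local equation of $P$ in
$Y^{\circ}$. In a local trivialization, $\sigma/z^{k}$ is integral over
$\cO_{\cT}$. The threefold $\cT$ is smooth at the generic points of $T_{0}$, so
we can restrict the integral equation to $T_{0}$. It shows that $\sigma/z^{k}$
is regular on $T_{0}'$. Thus the image of $M_{0}$ consists of sections which
vanish along $kP$ away from the special curves. This proves
\eqref{eqn-semicontinuity}.

\medskip

\textsf{Step 3.} The proposition holds under conditions (a) and (b).

\medskip

Let $X_{1} \to X$ be the blow-up of $h(x)$, with exceptional curve $E$.
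Let $\Sigma_{1}$ be the normalization of $X_{1}$ in $\CC(S)$, let $S_{1}$ be its
minimal resolution, and let $h_{1} : S_{1} \to X_{1}$ be the resulting cover.
Let $m$ be the local degree of $\Sigma \to X$ at $x$. Since $x$ is singular,
$m \ge 2$.

By (a) and (b), $\Sigma_{1}$ is obtained from $\Sigma$ by the normalized blow-up
of $\fm_{x}$ and the blow-up of $n - m$ smooth points. Hence
$\ell(\Sigma_{1}) = \ell(\Sigma) - 1$, and $\Lambda(h_{1}) \ge 0$ by induction.
We will show that $\Lambda(h) \ge \Lambda(h_{1})$.

The divisor $h_{1}^{*}E$ is the disjoint union of $n - m$ $(-1)$-curves and a
divisor $Z$ lying over $x$, with $Z^{2} = -m$.
Put $\kappa = K_{S_{1}}\cdot Z$. By Lemma \ref{lem-genus},
\begin{equation}\label{eqn-kappa}
	\kappa \ge m - 2.
\end{equation}
Since $S$ is the minimal resolution of $\Sigma$, there is a morphism
$S_{1} \to S$. It consists of at least $n - m$ blow-ups, and each of them lowers
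$K^{2} - c_{2}$ by two. Also $K_{S_{1}}\cdot h_{1}^{*}E = \kappa - (n - m)$ and
$c_{2}(X_{1}) = c_{2}(X) + 1$. Therefore
\begin{equation}\label{eqn-nu}
	\nu(h) - \nu(h_{1}) \ge 2(n - m) + (\kappa - (n - m)) - n = \kappa - m.
\end{equation}

The surfaces $T$ attached to $h$ and $h_{1}$ are birational, so we can choose a
common resolution $T'$. Let $D$ and $D_{1}$ be the two divisors on $T'$ given by
Definition \ref{dfn-defect}. They agree over $X \setminus \{h(x)\}$, and both
are supported over the diagonal of $\Sigma \times \Sigma$.
By (b), the only point of this diagonal over $h(x)$ which lies in the image of
$T'$ is $(x, x)$. So $G := D_{1} - D$ is supported over $(x, x)$.
In particular $D \cdot G = 0$, and
\[
	D^{2} - D_{1}^{2} = -G^{2}.
\]

Let $Z'$ be the part of the pull-back of $E$ to $T'$ which lies over $(x, x)$.
The inverse image in $T'$ of a small neighbourhood of $(x, x)$ has degree
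$m(m-1)$ over $X$, so $Z'^{2} = -m(m-1)$. The rest of the pull-back of $E$ is
disjoint from $D_{1}$. The full pull-back has degree zero on the special curves
of $h_{1}$. Since $D \cdot Z' = 0$, Lemma \ref{lem-numbers} for $h_{1}$ gives
\[
	G \cdot Z' = D_{1}\cdot Z'
	= (K_{S_{1}} - h_{1}^{*}K_{X_{1}})\cdot h_{1}^{*}E = \kappa + m.
\]
The intersection form on the curves over $(x, x)$ is negative definite.
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eqn-D}
	D^{2} - D_{1}^{2} = -G^{2} \ge \frac{(\kappa + m)^{2}}{m(m-1)}.
\end{equation}
Adding \eqref{eqn-nu} and \eqref{eqn-D}, and using \eqref{eqn-kappa} and
$m \ge 2$, we obtain
\[
	\Lambda(h) - \Lambda(h_{1})
	\ge \kappa - m + \frac{(\kappa + m)^{2}}{m(m-1)}
	\ge -2 + \frac{4(m-1)}{m} \ge 0. \qedhere
\]
\end{proof}

\section{Proof of the main theorems}
\label{sec-proof}

Proposition \ref{prop-positivity} bounds $D^{2}$ from below. Birationality
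bounds it from above, by the computation used in Zariski's lemma on fibres.

\begin{lemma}\label{lem-upper}
Let $h$ be a cover, and let $\Gamma$ be a nef divisor on $T'$ with
$\Gamma \ge P$. Suppose that every special curve $C$ is a component of $\Gamma$
and satisfies $\Gamma \cdot C = 0$. Then
\[
	\nu(h) + P \cdot \Gamma \ge 0.
\]
\end{lemma}

\begin{proof}
Write $\Gamma = \sum \Gamma_{i}$, where the $\Gamma_{i}$ are positive multiples
of distinct irreducible curves. Then $D = \sum d_{i}\Gamma_{i}$ for some
$d_{i} \in \QQ$. For each $i$, either $\Gamma_{i}\cdot \Gamma = 0$, or the curve
is not special and $0 \le d_{i} \le 1$. Thus
\[
\begin{split}
	D^{2} &= \sum_{i} d_{i}^{2}\,\Gamma_{i}\cdot \Gamma
	- \sum_{i < j}(d_{i} - d_{j})^{2}\,\Gamma_{i}\cdot \Gamma_{j}\\
	&\le \sum_{i} d_{i}\,\Gamma_{i}\cdot \Gamma
	= D \cdot \Gamma = P \cdot \Gamma.
\end{split}
\]
Now apply Proposition \ref{prop-positivity}.
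\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-pinch}]
Let $h : S \to \PP^{2}$ be the composition of $f$ with a linear projection whose
centre misses $f(S)$. It contracts the same curves as $f$, so it is a cover.
Let $y \in H^{0}(S, L)$ be the pull-back of a general linear form on $\PP^{N}$.
On $T'$, both $p_{1}^{*}L$ and $p_{2}^{*}L$ are identified with the pull-back of
$\cO_{\PP^{2}}(1)$. So we can form the section $p_{1}^{*}y - p_{2}^{*}y$.

Since $f$ is birational onto its image, $y$ separates the points of a general
fibre of $h$. Hence this section is nonzero on every component of $T'$.
Let $\Gamma$ be its divisor. Locally the section has the form $w(p) - w(q)$,
where $w$ is a regular function on $\Sigma$. Therefore $\Gamma \ge P$, and
$\Gamma$ contains the special curves. It is nef and has degree zero on these
curves. By Lemmas \ref{lem-upper} and \ref{lem-numbers},
\[
	0 \le \nu(h) + P \cdot \Gamma
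	= (K_{S}^{2} - c_{2}(S) + 3K_{S}\cdot L + 3L^{2}) + (K_{S} + 3L)\cdot L.
	\qedhere
\]
\end{proof}

For the other two theorems we use the covers introduced by Pardini
(\cite{Par05}). Given $a : S \to A$, fix a very ample divisor $\Theta$ on $A$
and put $L = a^{*}\Theta$. For $d \ge 1$, let $S_{d}$ be a connected component
of the pull-back to $S$ of the multiplication map $[d] : A \to A$. It is an
\'etale cover of $S$, say of degree $e_{d}$, with a morphism
$a_{d} : S_{d} \to A$ lifting $a$. Put $L_{d} = a_{d}^{*}\Theta$.
Since $[d]^{*}\Theta \equiv d^{2}\Theta$, the divisor $L_{d}$ is numerically
equivalent to the pull-back of $L/d^{2}$.

\begin{proof}[Proof of Theorem \ref{thm-main}]
The surface $S$ is minimal and not ruled, so $K_{S}$ is nef. Hence $K_{S_{d}}$
is nef, and $S_{d}$ has no $(-1)$-curve. The morphism $a_{d}$ is birational onto
its image, because it is obtained from $a$ by an \'etale base change.
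Apply Theorem \ref{thm-pinch} to the composition of $a_{d}$ with the embedding
given by $\Theta$, and divide by $e_{d}$. We get
\[
	K_{S}^{2} - c_{2}(S) + \frac{4}{d^{2}}K_{S}\cdot L
	+ \frac{6}{d^{4}}L^{2} \ge 0.
\]
Letting $d \to \infty$ gives $K_{S}^{2} \ge c_{2}(S)$. By Noether's formula,
$12\chi(\cO_{S}) = K_{S}^{2} + c_{2}(S) \le 2K_{S}^{2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-slope}]
Let $F_{d}$ be a general fibre of $S_{d} \to B$. It may be disconnected, and
$a_{d}$ maps it birationally onto its image. A general pencil in $|\Theta|$ has
$L_{d}^{2}$ simple base points on $S_{d}$. Let $\widehat{S}$ be their blow-up.
The pencil and the map to $B$ define a generically finite morphism
\[
	h : \widehat{S} \to X := B \times \PP^{1}
\]
of degree $L_{d}\cdot F_{d}$.

Let $C$ be a component of a fibre of $S_{d} \to B$ such that $a_{d}(C)$ is a
curve. Since $A$ contains no line, the members of $|\Theta|$ containing
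$a_{d}(C)$ form a subspace of codimension at least three. The union of these
subspaces over all $C$ has codimension at least two, so our pencil avoids it.
The exceptional curves of $\widehat{S} \to S_{d}$ map onto $\PP^{1}$.
Thus the curves contracted by $h$ are exactly the fibre components contracted by
$a_{d}$. They miss the base points, and they have non-negative canonical degree
because $\pi$ is relatively minimal. So $h$ is a cover.

Let $y_{0}, y_{1}$ be the pull-backs of two general sections of $\cO(\Theta)$.
The points of a general fibre of $h$ have distinct images in $A$, so they are
separated by $y_{1}/y_{0}$. Hence
$p_{1}^{*}y_{0}\, p_{2}^{*}y_{1} - p_{1}^{*}y_{1}\, p_{2}^{*}y_{0}$ defines a
divisor $\Gamma$ on $T'$, of nef class $p_{1}^{*}L_{d} + p_{2}^{*}L_{d}$.
This section comes from $A \times A$ and vanishes on its diagonal.
Each special curve maps to a point of that diagonal. So $\Gamma$ satisfies the
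assumptions of Lemma \ref{lem-upper}. By Lemma \ref{lem-numbers},
\[
\begin{split}
	0 \le\;& \nu(h) + 2(K_{\widehat{S}} - h^{*}K_{X})\cdot L_{d}\\
	=\;& K_{S_{d}}^{2} - c_{2}(S_{d}) - (2b-2)K_{S_{d}}\cdot F_{d}\\
	&+ 4K_{S_{d}}\cdot L_{d} + 4L_{d}^{2} - 4(2b-2)F_{d}\cdot L_{d}.
\end{split}
\]
The three terms in the last line are $O(e_{d}/d^{2})$. Dividing by $e_{d}$ and
letting $d \to \infty$, we obtain
\[
	K_{S}^{2} - c_{2}(S) - 4(g-1)(b-1) \ge 0.
\]
By Noether's formula and the equality
$K_{\pi}^{2} = K_{S}^{2} - 8(g-1)(b-1)$, the left side is
$2K_{\pi}^{2} - 12\chi_{\pi}$.
\end{proof}

\begin{remark}
One singular case of Theorem \ref{thm-pinch} was known in another form.
Let $S$ be the minimal resolution of a surface in $\PP^{3}$ with a single
singular point. Let $p_{g}$, $\mu$, $Z_{K}$ and $E$ be the geometric genus,
Milnor number, canonical cycle and exceptional set of the singularity.
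The left side of Theorem \ref{thm-pinch} is then $2(6p_{g} + Z_{K}^{2})$.
By Laufer's formula $1 + \mu = 12p_{g} + Z_{K}^{2} + \chi_{top}(E)$
(\cite{Lau77}), the theorem becomes
\[
	6p_{g} \le \mu + 1 - \chi_{top}(E).
\]
This inequality is due to Enokizono (\cite{Eno21}). It is not used in the
proofs above.
\end{remark}

\end{document}
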